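\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\ee}{\mathfrak e}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}

\title{Future stability of the self-similar wave map at critical regularity and without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave maps from $(1+n)$-dimensional Minkowski spacetime to the $n$-sphere near the explicit self-similar solution, in the direction of time in which this solution expands. For every $n\ge3$ we prove that it is asymptotically stable under all perturbations of the Cauchy data that are small in the critical space $\dot H^{n/2}\times\dot H^{n/2-1}$. No symmetry is assumed, and the Sobolev exponent cannot be lowered. Earlier results concern co-rotational maps, either in odd dimensions at higher regularity or in dimension four.
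\end{abstract}

\maketitle

\section{Introduction}
A \emph{wave map} from Minkowski spacetime $\R^{1,n}$ to the unit sphere $\Sp^n\subset\R^{n+1}$ is a solution of
\begin{equation}\label{wm}
\Box U+(\pt^\alpha U\cdot\pt_\alpha U)U=0 .
\end{equation}
Indices are raised with $\operatorname{diag}(-1,1,\dots,1)$ and summed when repeated, and $\Box=\pt^\alpha\pt_\alpha$. We write $X=(t,x)$ and $\pt=(\pt_t,\nabla)$, and $|X|$ is the Euclidean length.

Dilations map solutions to solutions and preserve the norm of $\pt U$ in
\[
\HH:=\dot H^{n/2-1}(\R^n).
\]
The conserved energy controls only $\nm{\pt U}_{L^2}$, so the equation is \emph{energy-supercritical} for $n\ge3$. We assume $n\geq 3$ throughout. Smooth data of small critical norm lead to global smooth solutions \cite{Tao}, while large data may blow up \cite{Shatah}.

\subsection{The explicit solution}
Set $\nu=n-2$. The map
\[
U^*(t,x)=\frac1{\nu t^2+|x|^2}\begin{pmatrix}2\sqrt\nu\,tx\\ \nu t^2-|x|^2\end{pmatrix}
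\]
solves Eq.~\eqref{wm} away from $X=0$ and is homogeneous of degree zero \cite{Shatah,TS,BB}. Backward in time it blows up at the origin. For $t\ge1$ it is a smooth solution that does not disperse. Its critical norm is infinite, because $|\pt_tU^*|\simeq|x|^{-1}$ for large $|x|$.

\subsection{Perturbations}
We use two descriptions of a nearby wave map $U$. The difference $\phi:=U-U^*$ solves
\begin{equation}\label{phieq}
\Box\phi+Q^*\phi=-\mu U,\qquad Q^*:=\pt^\alpha U^*\cdot\pt_\alpha U^*,\qquad \mu:=2\pt^\alpha U^*\cdot\pt_\alpha\phi+\pt^\alpha\phi\cdot\pt_\alpha\phi ,
\end{equation}
and we measure it by the \emph{relative energies}
\[
E_p(t):=\int_{\R^n}|X|^{-p}\,\ee\,dx,\qquad \ee:=|\pt\phi|^2+|X|^{-2}|\phi|^2 .
\]
For the second description let $\mathbf e$ be the north pole and $\RR:=2vv^T-\mathrm{Id}$, where $v$ is the unit vector in the direction of $(x,\sqrt\nu\,t)$. Then $\RR$ is orthogonal, $\RR^2=\mathrm{Id}$ and $\RR\mathbf e=U^*$. Put $V:=\RR U=\mathbf e+\psi$, so that $\psi=\RR\phi$. With $a_\alpha:=\RR\pt_\alpha\RR$, $b:=\RR\Box\RR$ and $\Pi:=\mathrm{Id}-VV^T$, Eq.~\eqref{wm} becomes
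\begin{equation}\label{psieq}
\Box\psi=-V\,\pt^\alpha V^T\pt_\alpha V+\GG,\qquad \GG:=-2\Pi a^\alpha\pt_\alpha\psi-\Pi bV .
\end{equation}
Since $U^*$ is a wave map, $\Pi bV$ vanishes when $\psi=0$. The coefficients $a$ and $b$ are smooth for $X\ne0$ and homogeneous of degrees $-1$ and $-2$. The homogeneity of $\RR$ gives
\begin{equation}\label{radial}
X^\alpha a_\alpha=0 .
\end{equation}

\subsection{Main results}
\begin{theorem}\label{main}
Let $n\ge3$ and $0<p\le n-2$. There exists $\eps_0>0$ with the following property. For all smooth data $(F_1,F_2):\R^n\to T\Sp^n$ with
\begin{equation}\label{small}
\eps:=\nm{\nabla F_1-\nabla U^*(1,\cdot)}_\HH+\nm{F_2-\pt_tU^*(1,\cdot)}_\HH\le\eps_0 ,
\end{equation}
Eq.~\eqref{wm} has a unique solution $U\in C^\infty([1,\infty)\times\R^n,\Sp^n)$ with $(U,\pt_tU)|_{t=1}=(F_1,F_2)$. The difference $\phi=U-U^*$ has the following properties.
\begin{enumerate}
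\item[(a)] It stays small in the critical norm: $\sup_{t\ge1}\nm{\pt\phi(t)}_\HH\lesssim\eps$.
\item[(b)] We have $U(t,t\,\cdot)\to U^*(1,\cdot)$ in $H^s_{\rm loc}(\R^n)$ as $t\to\infty$ for every $s<n/2$, and
\[
\int_1^\infty\nm{\phi(t)}_{L^\infty(|x|\le t)}^2\,\frac{dt}t\lesssim\eps^2 .
\]
\item[(c)] If $E_p(1)<\infty$, then $E_p(t)\lesssim E_p(1)$ for all $t\ge1$. In particular,
\[
\nm{U(t,t\,\cdot)-U^*(1,\cdot)}_{H^1(\B^n)}\lesssim t^{-\frac{n-2-p}2}E_p(1)^{1/2}.
\]
\end{enumerate}
\end{theorem}

The constants depend only on $n$ and $p$, so rough data can be reached by approximation.

\begin{corollary}\label{rough}
If $(F_1,F_2):\R^n\to T\Sp^n$ satisfies \eqref{small} but is not smooth, then there is a global weak solution with these data for which \textup{(a)}, \textup{(b)} and \textup{(c)} hold.
\end{corollary}

\subsection{Discussion}
\begin{remark}
The exponent $n/2$ is optimal. For small $\tau>0$, cut off the polar angle to obtain co-rotational data that agree with those of $U^*(1+\tau-t,x)$ for $|x|\le\tau$ and with those of $U^*$ for $|x|\ge2\tau$. The solution blows up no later than $t=1+\tau$. The perturbation has size $O(\tau^{n/2-s})$ in $H^s\times H^{s-1}$, which tends to zero if $1\le s<n/2$.
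\end{remark}

\begin{remark}
No modulation is needed, as the limit in (b) is $U^*$ itself. For large $t$ the root mean square of $\nabla U$ over $|x|\le t$ is therefore comparable to $t^{-1}$. Hence non-dispersive behaviour occurs for a set of smooth data that is open in the critical topology. If the perturbation has finite energy, then (c) gives any rate below $\frac n2-1$, with $\eps_0$ depending on the rate.
\end{remark}

\subsection{Proof strategy}
The coefficients in Eq.~\eqref{psieq} are large and scale like the wave operator. We treat frequencies below and above $|X|^{-1}$ by different methods.
\begin{itemize}
\item Low frequencies are controlled by a weighted estimate for the relative energy. Its nonlinear errors only involve $\nm{\pt\phi}_{L^n}$. Inside the light cone it rests on the positivity of a quadratic form, which we prove for all angular momenta at once.
\item At high frequencies the problem is the term $a^\alpha\pt_\alpha\psi$, whose coefficient is not integrable in time. By \eqref{radial}, its contraction with the direction of a light ray is integrable along that ray. We remove the term by parallel transport.
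\item The cubic term is renormalised as in the small-data theory. This perturbs $a$ by an amount that is only square summable over dyadic scales. A Morawetz estimate built on the convexity of $|X|$ absorbs the error, again thanks to \eqref{radial}.
\end{itemize}

\subsection{Related results}
Bonk and Donninger \cite{BD} proved the asymptotic stability of $U^*$ inside a forward light cone for odd $n$. Their perturbations are co-rotational, are prescribed on a hyperboloid, and are small in a weighted Sobolev space of integer order $k>n/2+1$. Sanwal, Sch\"orkhuber and Wallauch \cite{SSW} proved orbital stability in the critical norm on the whole space for co-rotational maps with $n=4$. Theorem~\ref{main} removes the symmetry and the restrictions on $n$, and gives asymptotic stability at the critical regularity. It does not reproduce the weighted higher-order estimates on hyperboloids and the pointwise rate of \cite{BD}, nor does it cover the other profiles treated in \cite{SSW}. Further large global co-rotational solutions appear in \cite{CK,Germain}. The stability of the blowup of $U^*$ without symmetry is proved in \cite{DM}.

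Several ideas are borrowed. The function spaces are due to Tataru \cite{Tataru} and Tao \cite{Tao}, and Lemma~\ref{gauge} is Tao's renormalisation with a forcing term added. The cancellation in the relative energy is the one behind Struwe's weak-strong uniqueness theorem \cite{Struwe}. Parametrices obtained by integrating a connection along light rays go back to \cite{RT,KS}. Symmetry modes serve as positive comparison solutions in the radial analysis of \cite{BD}.

\subsection{Notation}
We write $f_k=P_kf$ for the spatial Littlewood--Paley piece supported in $2^{k-1}\le|\xi|\le2^{k+1}$, and $f_{<k}$, $f_{\ge k}$ accordingly. Constants belong to $f_{<k}$. The multiplier $Q_j$ localises to $||\tau|-|\xi||\simeq2^j$. Mixed norms $L^qL^r$ are taken in $t$ first and $x$ second, and $\B^n$ is the unit ball. We fix a smooth radial function $\beta$ that vanishes on the unit ball and equals $1$ outside the ball of radius $2$.

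For $R>0$, the class $\Sigma^j_R$ consists of the functions on $\R^{1+n}$ with $|\pt^\gamma g|\le C_\gamma(R+|X|)^{j-|\gamma|}$ for all $\gamma$. Implicit constants may depend on the $C_\gamma$, but never on $R$ or on the time interval. Finally, $\pt^\perp f$ is the component of the vector $(\pt^\alpha f)_\alpha$ that is orthogonal to $X$ in the Euclidean sense. Thus \eqref{radial} gives $|a^\alpha\pt_\alpha f|\lesssim|X|^{-1}|\pt^\perp f|$.

\section{Free wave evolution}
\subsection{Function spaces}
Let $S[k]$ and $N[k]$ be the spaces of \cite[Section 10]{Tao}. On a compact time interval we use their restriction norms and set
\[
\nm f_S=\sum_k\nm{f_k}_{S[k]},\qquad\nm F_N=\sum_k\nm{F_k}_{N[k]},\qquad\nm g_{S^\infty}=\nm g_{L^\infty}+\sup_k\nm{g_k}_S .
\]
We need only the following properties.

\begin{theorem}[Tao]\label{tao}
There is $\delta\in(0,\frac18]$ such that the following holds.
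\begin{enumerate}
\item[(i)] The norms are invariant under spacetime translations and under the scalings $f(2^jX)$ for $S$ and $2^{2j}F(2^jX)$ for $N$.
\item[(ii)] For every time $t_0$ in the interval,
\[
\nm{\pt f_k}_{L^\infty\HH}\lesssim\nm{f_k}_S\lesssim\nm{\pt f_k(t_0)}_\HH+\nm{\Box f_k}_N,\qquad\nm{F_k}_N\lesssim\nm{F_k}_{L^1\HH}.
\]
On $\R^{1+n}$, $\nm{Q_j\pt f_k}_{L^2\HH}\lesssim2^{-j/2}\nm{f_k}_S$ and $|\iint f F_0|\lesssim\sum_{|k|\le2}\nm{f_k}_S\nm{F_0}_N$.
\item[(iii)] For $j\le k-5$,
\[
\nm{g_{\le j}f_k}_S\lesssim\nm g_{S^\infty}\nm{f_k}_S,\quad\nm{g_{\le j}F_k}_N\lesssim\nm g_{S^\infty}\nm{F_k}_N,\quad\nm{F_jf_k}_N\lesssim\nm{F_j}_N\nm{f_k}_S .
\]
\item[(iv)] If $k^*$ denotes the largest of the indices $k_i$, then
\begin{align}
\nm{P_k(f_{k_1}g_{k_2})}_S+\nm{P_k(\pt^\alpha f_{k_1}\pt_\alpha g_{k_2})}_N&\lesssim2^{-\delta|k^*-k|}\nm{f_{k_1}}_S\nm{g_{k_2}}_S,\notag\\
\nm{P_k(f_{k_1}\pt^\alpha g_{k_2}\pt_\alpha h_{k_3})}_N&\lesssim2^{-\delta|k^*-k|-\delta(k_1-\min(k_2,k_3))_+}\nm{f_{k_1}}_S\nm{g_{k_2}}_S\nm{h_{k_3}}_S.\label{tri}
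\end{align}
\end{enumerate}
\end{theorem}

These statements come from \cite[Theorem 3]{Tao} and from the construction of the spaces and the proofs in Sections 10--18 of that paper, which cover all $n\ge2$. The norm $S^\infty$ is Tao's $S(c)$ with $c\equiv1$. See \cite[Section 2.3]{ST} for a formulation with this norm when $n=2$.

By (iii) and (iv), $S^\infty$ is an algebra and
\begin{equation}\label{mult}
\nm{P_j(gf_k)}_S\lesssim2^{-\delta(k-j)_+}\nm g_{S^\infty}\nm{f_k}_S .
\end{equation}
By (i), all product estimates remain true for the expressions $L(f,g,\dots)$ obtained by integrating products of spatial translates against a measure of bounded mass. We recall from \cite[Lemma 2]{Tao} that $P_k(fg)-fg_k=2^{-k}L(\nabla f,g)$.

For functions that do not decay in time, $\nm f_S$ on $\R$ means the supremum over all compact intervals. The modulation bound in (ii) persists by Fatou's lemma. Multipliers that are not constant near infinity are cut off at a radius that is then sent to infinity.

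\begin{lemma}\label{symbol}
If $g\in\Sigma^0_R$, then $\nm g_{S^\infty}\lesssim1$.
\end{lemma}
\begin{proof}
Let $|\gamma|\in\{1,2\}$ and split $\pt^\gamma g$ smoothly into pieces supported in $|X|\simeq2^m$. By Bernstein's inequality, $P_j$ of such a piece has $L^2_x$ norm
\[
\lesssim2^{j(|\gamma|-n/2)}\min\{2^{(j+m)(n-|\gamma|)},2^{-2(j+m)}\},
\]
and it vanishes unless $|t|\lesssim2^m$. Since $n\ge3$, summation gives $\nm{\pt g_j(0)}_\HH+\nm{\Box g_j}_{L^1\HH}\lesssim1$. Now apply (ii).
\end{proof}

The next lemma makes continuity arguments possible.

\begin{lemma}\label{cont}
Let $f\in C_c^\infty([1,T_1]\times\R^n)$ and $M(T)^2:=\sum_k\nm{f_k}^2_{S([1,T])}$. For $1<T<T+h\le T_1$ and $h\le1$,
\[
M(1+h)\le C\nm{\pt f(1)}_\HH+C_fh,\qquad M(T+h)\le CM(T)+C_fh ,
\]
where $C$ depends only on $n$.
\end{lemma}
\begin{proof}
The first bound follows from (ii), as does $\nm{f_k}_S\le C_f2^{-2k}$ for $k\geq0$. This disposes of the frequencies with $2^kh>1$. If $2^kh\le1$, take a nearly optimal extension of $f_k|_{[1,T]}$ and mollify it in time at scale $h$. The result $g$ satisfies
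\[
\nm g_S+h\nm{\Box g}_{L^\infty\HH}\lesssim\nm{f_k}_{S([1,T])}.
\]
On $[1+h,T-h]$ we have $\nm{\Box(f_k-g)}_\HH\le C_fh2^{-|k|/2}$, and the rest of $[1,T+h]$ has length at most $3h$. Apply (ii) to $f_k-g$ and sum the squares.
\end{proof}

\subsection{Decay estimates}
\begin{lemma}\label{disp}
For every interval $J$, $\nm{\pt f_k}_{L^2(J)L^\infty}\lesssim2^k|J|^{1/2}\langle2^k|J|\rangle^{-1/8}\nm{f_k}_S$.
\end{lemma}
\begin{proof}
Extend $f_k$ to all times and assume $k=0$ and $\nm{f_0}_S=1$. By Bernstein's inequality we may assume $|J|\ge1$. Choose $2^{-i}\simeq|J|^{3/4}$ and let $g=Q_{<i}f_0$. By (ii),
\[
\nm{\pt(f_0-g)}_{L^2L^2}\lesssim|J|^{3/8},\qquad\nm{\Box g}_{L^1(J)L^2}\lesssim|J|^{1/2}2^{i/2}\simeq|J|^{1/8}.
\]
The first bound shows that $\nm{\pt g}_{L^2}\lesssim1$ at some time in $J$. The $L^4L^\infty$ Strichartz estimate then gives $\nm{\pt g}_{L^2(J)L^\infty}\lesssim|J|^{1/4+1/8}$. Bernstein's inequality handles $f_0-g$.
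\end{proof}

\begin{lemma}\label{mor}
If $v$ is defined on $\R^{1+n}$ and has frequency $|\xi|\simeq1$, then
\[
\nm{\langle X\rangle^{-1/2}\pt^\perp v}_{L^2L^2}\lesssim\nm v_S+\nm{\Box v}_N .
\]
\end{lemma}
\begin{proof}
The part of $\pt v$ with $|\tau|\gg1$ lies in $L^2L^2$ by (ii). We may therefore assume $|\tau|\lesssim1$, and then $\nm{\pt v}_S\lesssim\nm v_S$ by (i). For compactly supported $\rho$, integration by parts gives
\[
\iint\pt_\alpha\pt_\gamma\rho\,\pt^\alpha v\,\pt^\gamma v=\tfrac14\iint(\Box^2\rho)v^2-\iint\Box v\,\big(\pt^\alpha\rho\,\pt_\alpha v+\tfrac12(\Box\rho)v\big).
\]
Take $\rho=\langle X\rangle(1-\beta(X/R))$ with $R\geq1$, which is bounded in $\Sigma^1_1$. By Lemma~\ref{symbol}, \eqref{mult} and the duality in (ii), the right-hand side is $O(\nm v_S^2+\nm v_S\nm{\Box v}_N)$. On $|X|\le R$ the integrand on the left is at least $\langle X\rangle^{-1}|\pt^\perp v|^2$. The region $R\le|X|\le2R$ contributes $O(\nm{\pt v}^2_{L^\infty L^2})$. Let $R\to\infty$.
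\end{proof}

\section{Linearised evolution}
\subsection{Positivity inside the light cone}
For $y\in\B^n$ and $r=|y|$, set $\lambda(r)=2\sqrt\nu/(\nu+r^2)$. Then $Q^*(1,y)=(n-r^2)\lambda^2$. The form associated with Eq.~\eqref{phieq} in similarity variables is
\[
\mathcal Q(u):=\int_{\B^n}|\nabla u|^2-|y\cdot\nabla u|^2+\Big(\frac{n^2-1}4-(n-r^2)\lambda^2\Big)|u|^2\,dy .
\]

\begin{lemma}\label{pos}
If $u\in C^\infty(\overline{\B^n},\R^{n+1})$ and $u\cdot U^*(1,\cdot)=0$, then $\mathcal Q(u)\ge0$.
\end{lemma}
\begin{proof}
With $y=r\omega$ we have $U^*(1,y)=(\omega\sin\theta,\cos\theta)$, where
\[
\theta'=\lambda,\qquad\sin\theta=r\lambda,\qquad\gamma:=\cos\theta=\frac{\nu-r^2}{\nu+r^2}\in[0,1].
\]
Write $u=f\,(\omega\cos\theta,-\sin\theta)+(Z,0)$ with $Z\perp\omega$, and let $D$ be the covariant derivative on $\Sp^{n-1}$. Differentiation gives
\begin{multline*}
\mathcal Q(u)=\int_{\B^n}(1-r^2)\big(|\pt_rf|^2+|\pt_rZ|^2\big)+r^{-2}H_\gamma+\frac{n^2-1}4|u|^2\\-(n-1)\lambda^2f^2-(n-1-r^2)\lambda^2|Z|^2\,dy ,
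\end{multline*}
where $H_\gamma=|Df-\gamma Z|^2+|DZ+\gamma f\,\mathrm{Id}|^2$. The spherical mean of $f$ decouples from the rest, and for it $H_\gamma=(n-1)\gamma^2f^2$.

For $f$ of mean zero we claim that
\begin{equation}\label{ang}
\int_{\Sp^{n-1}}H_\gamma\ge(1-\gamma)^2\int_{\Sp^{n-1}}(n-1)f^2+|Z|^2 .
\end{equation}
The difference of the two sides is affine in $\gamma$, and it is nonnegative for $\gamma=1$. For $\gamma=0$ we use Poincar\'e's inequality for $f$ together with
\[
(n-2)\int|Z|^2=\int(\operatorname{tr}DZ)^2-\operatorname{tr}\big((DZ)^2\big)\le(n-2)\int|DZ|^2 .
\]
Here the equality is the Ricci identity and the inequality holds pointwise. This proves \eqref{ang}.

It remains to show that $\mathcal L_j=-r^{1-n}\pt_r\,r^{n-1}(1-r^2)\pt_r+\frac{n^2-1}4+W_j$ has a nonnegative form on $L^2(r^{n-1}dr)$ for
\[
W_0=(n-1)\Big(\frac{\gamma^2}{r^2}-\lambda^2\Big),\qquad W_1=-\frac{4(n-1)(\nu-r^2)}{(\nu+r^2)^2}.
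\]
Indeed, $W_0$ is the potential for the mean of $f$, and \eqref{ang} yields $W_1$ both for the rest of $f$ and for $Z$. Time and space translations of $U^*$ suggest the functions $h_0=r\lambda$ and $h_1=\lambda$. A computation shows
\[
\mathcal L_jh_j=(n-3)\Big(rh_j'+\frac{n+3}4h_j\Big).
\]
This is nonnegative, since $rh_0'=\gamma h_0$ and $rh_1'=(\gamma-1)h_1$. The form of $\mathcal L_j$ at a function $g$ equals
\[
\int_0^1\Big[(1-r^2)h_j^2\big|(g/h_j)'\big|^2+\frac{\mathcal L_jh_j}{h_j}|g|^2\Big]r^{n-1}dr\ge0 .
\]
There are no boundary terms, because $r^{n-1}(1-r^2)h_j'/h_j$ vanishes at both endpoints.
\end{proof}

\subsection{Removing the first-order term}
We set $\nm w_{Y_k}:=2^{k(n/2-1)}\nm{(2^{-k}+|X|)^{-1/2}\pt^\perp w}_{L^2L^2}$. In the next result the coefficient $B$ need not be small.

\begin{theorem}\label{lin}
Let $B_\alpha\in\Sigma^{-1}_{K2^{-k}}$ be matrix-valued with $X^\alpha B_\alpha=0$, where $K$ is large in terms of $n$ and the constants $C_\gamma$. Let $I=[t_0,t_1]\subset[0,\infty)$. Suppose that $w$ is smooth, decays rapidly in $x$, has frequency $2^{k-2}\le|\xi|\le2^{k+2}$, and solves
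\[
\Box w+2B^\alpha\pt_\alpha w=F+F'
\]
on $I\times\R^n$, where $F$ has frequency $|\xi|\simeq2^k$. Then, uniformly in $K$,
\[
\nm w_S+\nm w_{Y_k}\lesssim\nm{\pt w(t_0)}_\HH+\nm F_N+2^{k(n/2-1)}\nm{F'}_{L^1L^2}.
\]
\end{theorem}
\begin{proof}
\emph{Step 1: reduction.} Rescale to $k=0$. Let $\pi(\xi)$ be a cutoff that equals $1$ for $\frac14\le|\xi|\le4$ and is supported in $\frac18\le|\xi|\le8$. The operator
\[
\mathcal P=\Box+2B^\alpha_{<-20}\,\pi(D)\pt_\alpha
\]
preserves Fourier support in $\mathcal D=\{\frac1{16}\le|\xi|\le16\}$. Since $B-B_{<-20}\in\Sigma_K^{-2}$, we have
\[
\nm{\mathcal Pw}_N\lesssim\nm F_N+\nm{F'}_{L^1L^2}+K^{-1}\nm w_S .
\]
So it suffices to prove the estimate for $\mathcal Pw=F$ with $F$ and the data at frequencies in $\mathcal D$.

Put $\mathcal M=\nm{\pt w(t_0)}_\HH+\nm F_N$. We construct $w'$ with frequencies in $\mathcal D$ such that, on $I$,
\begin{equation}\label{approx}
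\nm{w'}_S+\nm{w'}_{Y_0}\lesssim\mathcal M,\qquad\nm{\pt(w'-w)(t_0)}_\HH+\nm{\mathcal Pw'-F}_N\lesssim K^{-1/2}\mathcal M .
\end{equation}
We can then repeat the construction for $w-w'$ and sum a geometric series. The remainders tend to zero, because the desired estimate holds with an $I$-dependent constant by Theorem~\ref{tao}(ii) and Gr\"onwall's inequality.

\emph{Step 2: the symbol.} Write $\Xi=(\tau,\xi)$ and $q(\Xi)=\pi(\xi)q_0(|\tau|/|\xi|)$, where $q_0\in C_c^\infty((\frac12,2))$ equals $1$ near $1$. On the support of $q$ let $\ell^\alpha=\Xi^\alpha/\Xi^0$, so that $\ell^0=1$ and $|\ell|\le3$. On $\Omega=\{t\ge-(K+|X|)/100\}$ define the matrix $g(X,\Xi)$ by
\begin{equation}\label{transport}
\ell^\alpha(\pt_\alpha g+qB_\alpha g)=0,\qquad\lim_{s\to\infty}g(X+s\ell,\Xi)=\mathrm{Id}.
\end{equation}
Off the support of $q$ set $g=\mathrm{Id}$.

For $X\in\Omega$ and $s\ge0$ we have $K+|X+s\ell|\simeq K+|X|+s$. The hypothesis on $B$ gives
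\[
\ell^\alpha B_\alpha(X+s\ell)=-s^{-1}X^\alpha B_\alpha(X+s\ell).
\]
Using the left-hand side for $s\le K+|X|$ and the right-hand side otherwise, we find
\[
\big|\pt_X^\gamma\pt_\Xi^{\gamma'}\big[q\,\ell^\alpha B_\alpha(X+s\ell)\big]\big|\lesssim(K+|X|)^{1-|\gamma|}(K+|X|+s)^{-2}.
\]
This is integrable in $s$. Hence $g$ is well defined, and Gr\"onwall's inequality yields $|\pt_X^\gamma\pt_\Xi^{\gamma'}g^{\pm1}|\lesssim(K+|X|)^{-|\gamma|}$ on $\Omega$.

Choose $\chi\in\Sigma^0_K$ supported in $\Omega$ and equal to $1$ for $t\ge0$. Let $G_\pm$ be the spacetime pseudodifferential operators, in the left quantisation, with symbols
\[
g_\pm=\mathrm{Id}+P_{<-20}\big[\chi(g^{\pm1}-\mathrm{Id})\big].
\]
The projection acts in $x$. On $t\ge0$, the difference $g_\pm-g^{\pm1}$ agrees with a symbol in $\Sigma^{-j}_K$ for every $j$.

Say that $u\mapsto\int\kappa(X,Y)u(X-Y)\,dY$ has \emph{order} $j$ if $\langle Y\rangle^m\pt_Y^\gamma\kappa(\cdot,Y)$ is bounded in $\Sigma^j_K$ for all $m$ and $\gamma$. Then $G_\pm-\mathrm{Id}$ has order $0$. Taylor expansion of the kernels shows that $[\pi(D),G_+]$ has order $-1$, and that $G_+G_--\mathrm{Id}$ agrees on $t\ge0$ with an operator of order $-1$. The kernels of $G_\pm-\mathrm{Id}$ and $G_+G_--\mathrm{Id}$ have $x$-frequency below $2^{-15}$, and their output has frequency in $\mathcal D$. By Lemma~\ref{symbol} and Theorem~\ref{tao}(i),(iii), the operators $G_\pm$ are bounded on $S$ and on $N$ at frequency $\simeq1$, and
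\begin{equation}\label{inverse}
\nm{(G_+G_--\mathrm{Id})F}_{N(I)}\lesssim K^{-1}\nm F_{N(\R)} .
\end{equation}

\emph{Step 3: the approximate solution.} Extend $F$ to all times with comparable norm. Let $u$ solve $\Box u=F$ with the data of $w$ at $t_0$. Let $v$ solve $\Box v=G_-F$ with the data of $G_-u$ at $t_0$, and put $w'=G_+v$. Then
\[
\nm u_S+\nm v_S+\nm{\Box v}_N+\nm{w'}_S\lesssim\mathcal M .
\]
The bound in $Y_0$ follows from Lemma~\ref{mor} applied to the translates $v(\cdot-Y)$. Terms in which the derivative falls on the kernel are bounded by $\nm{\langle X\rangle^{-3/2}v}_{L^2L^2}\lesssim\mathcal M$.

Next, $\Box(v-G_-u)=-[\Box,G_-]u$ is $O(\mathcal M/K)$ in $L^\infty L^2$. Hence
\[
\nm{\pt(v-G_-u)(t)}_{L^2}\lesssim|t-t_0|\mathcal M/K .
\]
Since $w'-u=G_+(v-G_-u)+(G_+G_--\mathrm{Id})u$, the error in the data is $O(\mathcal M/K)$.

Finally, \eqref{transport} gives $\Xi_\alpha(\pt^\alpha g+\pi B^\alpha g)=(\pi-q)\Xi_\alpha B^\alpha g$. Therefore, on $t\ge0$,
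\[
\mathcal Pw'=G_+G_-F+2B^\alpha_{<-20}G_+(\pi-q)(D)\pt_\alpha v+\mathcal E ,
\]
where $\mathcal E$ consists of operators of order $-2$ applied to $v$ and $\pt v$. Thus $\nm{\mathcal E}_{L^1L^2}\lesssim\mathcal M/K$. The symbol $\pi-q$ is supported at distance $\gtrsim1$ from the cone, so $\nm{(\pi-q)(D)\pt v}_{L^2L^2}\lesssim\mathcal M$. As $\nm B_{L^2L^\infty}\lesssim K^{-1/2}$, the middle term is $O(K^{-1/2}\mathcal M)$ in $L^1L^2$. Together with \eqref{inverse}, this proves \eqref{approx}.
\end{proof}

\section{Nonlinear evolution}
\begin{definition}
A \emph{classical perturbation} on $I=[1,T]$ is a smooth wave map $U$ on $I\times\R^n$ for which $\phi=U-U^*$ has compact support.
\end{definition}

\subsection{The constraint}
The norm in \eqref{small} does not see constants, and Hardy's inequality fails in $\dot H^{n/2}$. The condition that the data lie in $T\Sp^n$ compensates for this.

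\begin{lemma}\label{hardy}
Fix $t\ge1$.
\begin{enumerate}
\item[(a)] If $(U,\pt_tU)(t)$ takes values in $T\Sp^n$ and $\nm{\pt\phi(t)}_\HH$ is small, then $E_{n-2}(t)\lesssim\nm{\pt\phi(t)}_\HH^2$.
\item[(b)] If $|\pt^\gamma g|\lesssim|X|^{-|\gamma|}$ for all $\gamma$, then $\nm{\pt(gf)(t)}_\HH\lesssim\nm{\pt f(t)}_\HH+\nm{|X|^{-n/2}f(t)}_{L^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling let $t=1$. Put $A_0=\B^n$ and $A_j=\{2^{j-1}\le|x|\le2^j\}$ for $j\ge1$.

(a) Let $z_j$ be the mean of $\phi$ over $A_j$, and let $\epsilon_j^2=2^{j(2-n)}\int_{A_j\cup A_{j+1}}|\pt\phi|^2$. Hardy's inequality in $\HH$ gives $\sum\epsilon_j^2\lesssim\nm{\pt\phi}_\HH^2$. By Poincar\'e's inequality, $|z_{j+1}-z_j|\lesssim\epsilon_j$, and it suffices to show $|z_j|\lesssim\epsilon_j$.

The constraints read $2U^*\cdot\phi+|\phi|^2=0$ and $\pt_tU^*\cdot\phi=-U\cdot\pt_t\phi$. Hence
\[
2^{-jn}\int_{A_j}\big|2U^*\cdot z_j+|z_j|^2\big|+2^j|\pt_tU^*\cdot z_j|\,dx\lesssim\epsilon_j .
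\]
The constant function and the components of $U^*$ are linearly independent on each $A_j$, so $|z_0|\lesssim\epsilon_0$. Moreover,
\[
z\mapsto2^{-jn}\int_{A_j}|U^*\cdot z|+2^j|\pt_tU^*\cdot z|\,dx
\]
is a norm on $\R^{n+1}$. It converges to a norm as $j\to\infty$, because $U^*\to-\mathbf e$ and $|x|\pt_tU^*-2\sqrt\nu(x/|x|,0)\to0$ at spatial infinity. Thus $|z_j|\lesssim\epsilon_j+|z_j|^2$ uniformly in $j$. By induction $z_j$ stays small, and the quadratic term can be absorbed.

(b) Let $(\chi_j)$ be a smooth partition of unity adapted to $(A_j)$. For $0\le s<n/2$ we have $\nm h_{\dot H^s}^2\simeq\sum_j\nm{\chi_jh}_{\dot H^s}^2$, a standard consequence of Hardy's inequality. After rescaling $A_j$ to unit size,
\[
\nm{\chi_j\pt(gf)}_\HH\lesssim\nm{\tilde\chi_j\pt f}_\HH+2^{-jn/2}\nm{\tilde\chi_jf}_{L^2}
\]
with slightly wider cutoffs $\tilde\chi_j$. Sum the squares.
\end{proof}

\subsection{Decay of the relative energy}
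\begin{theorem}\label{rel}
Let $p>0$. There is $\eta=\eta(n,p)>0$ such that every classical perturbation on $[1,T]$ with $\sup_t\nm{\pt\phi(t)}_\HH\le\eta$ satisfies
\[
E_p(T)+\int_1^T\!\!\int_{\R^n}|X|^{-p-1}\ee\,dx\,dt\lesssim E_p(1).
\]
\end{theorem}
\begin{proof}
Write $r=|x|$ and $e=\frac12|\pt\phi|^2$. Since both maps take values in the sphere,
\begin{equation}\label{sphere}
U\cdot\pt_\alpha\phi=-\phi\cdot\pt_\alpha U^*,\qquad U\cdot\phi=-U^*\cdot\phi=\tfrac12|\phi|^2 .
\end{equation}
Multiplying Eq.~\eqref{phieq} by $\pt_t\phi$ therefore gives
\begin{equation}\label{enid}
|\pt_te-\operatorname{div}(\pt_t\phi\cdot\nabla\phi)|\lesssim|X|^{-2}|\phi||\pt\phi|+|X|^{-1}|\phi||\pt\phi|^2 .
\end{equation}
Let $A$ be the ball $r\le t$ or an annulus $2^jt\le r\le2^{j+1}t$ with $j\geq0$. By the inequalities of H\"older and Sobolev and the embedding $\HH\subset L^n$,
\begin{equation}\label{cubic}
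\int_A\ee^{1/2}|\phi||\pt\phi|\lesssim\nm{\ee^{1/2}}_{L^2(A)}\nm\phi_{L^{2n/(n-2)}(A)}\nm{\pt\phi}_{L^n}\lesssim\eta\int_A\ee .
\end{equation}

\emph{Step 1: the exterior.} On $r\ge t$ let $f=r^{-p}\exp(-\Lambda t/r)$ with $\Lambda\ge2p$. Then $\pt_tf=-\Lambda f/r$ and $|\pt_rf|\le(\Lambda-p)f/r$. By \eqref{enid},
\begin{multline*}
\pt_t\big[f(e+r^{-2}|\phi|^2)\big]-\operatorname{div}(f\pt_t\phi\cdot\nabla\phi)\\
\le-\frac fr\Big(pe+\Lambda\frac{|\phi|^2}{r^2}-C\frac{|\phi|}r|\pt\phi|-C|\phi||\pt\phi|^2\Big),
\end{multline*}
with $C$ independent of $\Lambda$. Fix $\Lambda$ so large that the first two terms in the bracket dominate the third. After integration, the last term is absorbed by \eqref{cubic} if $\eta$ is small. This proves the claimed estimate on $r\ge t$, together with the flux bound
\begin{equation}\label{flux}
\int_1^T\!\!\int_{r=t}t^{-p}\big(e+\pt_t\phi\cdot\pt_r\phi+t^{-2}|\phi|^2\big)\,dS\,dt\lesssim E_p(1).
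\end{equation}
Note that $e+\pt_t\phi\cdot\pt_r\phi\ge\frac12|(\pt_t+\pt_r)\phi|^2$.

\emph{Step 2: the interior, top order.} Let
\[
\mathcal Z=T^{-p}\int_{r<T}\ee(T)\,dx+\int_1^T\!\!\int_{r<t}t^{-p-1}\ee\,dx\,dt .
\]
Differentiate $t^{-p}\int_{r<t}(e+t^{-2}|\phi|^2)$ in time. Using \eqref{enid}, \eqref{cubic}, \eqref{flux} and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{top}
\mathcal Z\lesssim E_p(1)+\int_1^T\!\!\int_{r<t}t^{-p-3}|\phi|^2\,dx\,dt .
\end{equation}

\emph{Step 3: the interior, lowest order.} Let $s=\log t$, $y=x/t$ and $u(s,y)=t^{(n-1)/2}\phi(t,x)$. All norms of $u$ are taken over $\B^n$. Then $\nm u_{H^1}^2+\nm{\pt_su}^2_{L^2}\simeq t\int_{r<t}\ee$, and Eq.~\eqref{phieq} becomes
\[
\pt_s^2u-(2y\cdot\nabla+n)\pt_su-\pt_i\big((\delta^{ij}-y^iy^j)\pt_ju\big)+\Big(\frac{n^2-1}4-Q^*(1,y)\Big)u=t^{\frac{n+3}2}\mu U .
\]
Since $X^\alpha\pt_\alpha U^*=0$, \eqref{sphere} gives $U\cdot\pt_su=\frac{n-1}4t^{(n-1)/2}|\phi|^2$. Hence
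\begin{equation}\label{simen}
\frac12\frac d{ds}\big(\nm{\pt_su}_{L^2}^2+\mathcal Q(u)\big)=\int_{\pt\B^n}|\pt_su|^2+\frac{n-1}4\,t\int_{r<t}\mu|\phi|^2dx .
\end{equation}
The last term is $O(\eta t\int_{r<t}\ee)$ by \eqref{cubic} and $|\phi|\le2$. The boundary term is bounded by a multiple of $t^2\int_{r=t}(|(\pt_t+\pt_r)\phi|^2+t^{-2}|\phi|^2)$.

The normal component of $u$ is $u\cdot U^*=-\frac12\phi\cdot u$. By Lemma~\ref{hardy}(a) we have $\nm{\phi(t,t\,\cdot)}_{W^{1,n}(\B^n)}\lesssim\eta$. As $u$ is a multiple of $\phi(t,t\,\cdot)$, the inequalities of H\"older and Sobolev give $\nm{u\cdot U^*}_{H^1}\lesssim\eta\nm u_{H^1}$. Applying Lemma~\ref{pos} to the tangential component, we get $\mathcal Q(u)\ge-C\eta\nm u_{H^1}^2$.

Now multiply \eqref{simen} by $e^{-(p+1)s}$, integrate, and use \eqref{flux}. This yields
\[
\int_0^{\log T}e^{-(p+1)s}\nm{\pt_su}_{L^2}^2\,ds\lesssim E_p(1)+\eta\mathcal Z .
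\]
By Hardy's inequality in $s$, the same bound holds for $\int e^{-(p+1)s}\nm u_{L^2}^2ds$. This is the last term in \eqref{top}, so $\mathcal Z\lesssim E_p(1)$ for small $\eta$.
\end{proof}

\subsection{The forcing term}
For the rest of the section let $U\ne U^*$ be a classical perturbation on $I=[1,T]$, and let $\eps=\nm{\pt\phi(1)}_\HH$. With $\sigma=\delta/10$ define
\[
c_k=\sup_j2^{-\sigma|j-k|}\nm{\psi_j}_{S(I)},\qquad\eps_k=\sup_j2^{-\sigma|j-k|}\nm{\pt\psi_j(1)}_\HH,\qquad d_k=\sum_{m\ge0}2^{-\sigma|k+m|}D_m ,
\]
where $D_m^2$ is the integral of $|X|^{1-n}\ee$ over $\{t\in I,\ 2^m\le|X|<2^{m+1}\}$. Consecutive terms of each of these three sequences differ by a factor of at most $2^\sigma$. We assume
\begin{equation}\label{boot}
\nm c_{\ell^2}+\sup_{t\in I}\nm{\pt\phi(t)}_\HH\le\eta .
\end{equation}
We will choose first a large constant $K$, then $\eta$, and then $\eps_0\geq\eps$. Only constants written as $C_K$ depend on $K$. Lemma~\ref{hardy} and Theorem~\ref{rel} with $p=n-2$ give
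\begin{equation}\label{weak}
\nm{(\eps_k)}_{\ell^2}+\nm d_{\ell^2}\lesssim\eps .
\end{equation}
In particular, we may assume $C_Kd_k\le\eta$ for all $k$.

We write $f\in\A$ if $\nm f_{L^\infty}\lesssim1$ and $\nm{f_j}_S\lesssim c_j$ for all $j$. By Theorem~\ref{tao}, $\A$ is closed under products, so it contains the polynomials in $\psi$. Lemma~\ref{disp} has two consequences for $f\in\A$. First, summing over dyadic time intervals,
\begin{equation}\label{int}
\int_I(2^{-k}+t)^{-1}\nm{\pt f_j(t)}_{L^\infty}\,dt\lesssim2^j\big(1+(k-j)_+\big)c_j .
\end{equation}
Second, on $\Gamma_m=\{t\in I,\ |X|\le2^{m+1}\}$ with $m\ge-1$,
\begin{equation}\label{osc}
\nm{f-f_{\le-m}(1,0)}_{L^2L^\infty(\Gamma_m)}\lesssim2^{m/2}c_{-m}.
\end{equation}
Here the lemma is applied to $f_j$ for $j>-m$, while the low frequencies satisfy $|\pt f_{\le-m}|\lesssim2^{-m}c_{-m}$.

For given $k$ set $R=K2^{-k}$ and
\[
\tilde a=P_{<k-20}\big(\beta(X/R)a\big)\in\Sigma^{-1}_R,\qquad\tilde b=P_{<k-20}\big(\beta(X/R)b\big)\in\Sigma_R^{-2}.
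\]
By \eqref{int},
\begin{equation}\label{int2}
\nm{\tilde a\,\pt f_{\le j}}_{L^1L^\infty}\lesssim2^j\eta\qquad\text{for }f\in\A,\ j\ge k-30 .
\end{equation}

\begin{lemma}\label{force}
We have $P_k\GG=-2\Pi_{<k-20}\,\tilde a^\alpha\pt_\alpha\psi_k+\GG'$, where
\[
\nm{\GG'}_{L^1\HH}\lesssim\Delta_k:=C_Kd_k+(K^{-1}+\eta)c_k .
\]
Moreover, $\nm{P_k\GG}_{L^1L^\infty}\lesssim2^k\eta$.
\end{lemma}
\begin{proof}
The entries of $\Pi bV$ are sums of terms $fb'$, where $b'$ is an entry of $b$ and $f$ is a polynomial in $\psi$ without constant term. Replacing $(a,b)$ by $(\tilde a,\tilde b)$ in this representation changes $\GG$ by $O(|X|^{-1}\langle X/R\rangle^{-n}\ee^{1/2})$. By the Cauchy--Schwarz inequality in time, $P_k$ of this error has $L^1\HH$ norm
\[
\lesssim\sum_{m\ge0}2^{(k+m)(n/2-1)}\langle2^{k+m}/K\rangle^{-n}D_m\le C_Kd_k .
\]
Next, $\nm{P_k(f\tilde b)}_{L^1\HH}\lesssim2^{-k}c_k\nm{\tilde b}_{L^1L^\infty}\lesssim K^{-1}c_k$.

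In $P_k(\Pi\tilde a^\alpha\pt_\alpha\psi)$ we decompose $\Pi$. For $j\ge k-20$ the piece $\Pi_j$ only meets $\psi_{\le j+30}$. Placing $\Pi_j$ in $L^\infty L^2$ and using \eqref{int2}, we get the bound $2^{(k-j)(n/2-1)}\eta c_j$. Its sum is $O(\eta c_k)$. For $\Pi_{<k-20}$ we commute with $P_k$, at the cost of
\[
2^{-k}\nm{\nabla(\Pi_{<k-20}\tilde a)}_{L^1L^\infty}\,c_k\lesssim(\eta+K^{-1})c_k .
\]
The last assertion follows from \eqref{int} and Bernstein's inequality.
\end{proof}

\subsection{Renormalisation}
\begin{lemma}\label{gauge}
For each $k$ there is a matrix $G\in\A$ of frequency at most $2^{k-15}$ such that
\[
\nm{G^TG-\mathrm{Id}}_{S^\infty}\lesssim\eta,\qquad\nm{\Box(G\psi_k)-GP_k\GG}_N\lesssim\eta c_k .
\]
\end{lemma}
\begin{proof}
We write $F\equiv F'$ if $\nm{F-F'}_N\lesssim\eta c_k$. We abbreviate $V_<=V_{<k-20}$ and $V_>=V-V_<$, and we let $\tilde P_k$ denote a wider projection to $|\xi|\simeq2^k$.

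\emph{Step 1: the paradifferential equation.} For any $j$ and $j-20\le k_2\le k_3$,
\begin{equation}\label{hh}
\nm{P_j(V\pt^\alpha\psi_{k_2}^T\pt_\alpha\psi_{k_3})}_N\lesssim2^{-\delta(k_3-j)/2}c_{k_2}c_{k_3}.
\end{equation}
For $V_{\le j-10}$ this follows from Theorem~\ref{tao}(iii) and the null form estimate in (iv). For the other frequencies of $V$ it follows by summing \eqref{tri}. Consequently $P_k(V\pt^\alpha V_>^T\pt_\alpha V_>)\equiv0$.

Three further expressions are negligible:
\[
\tilde P_kL(V_>,\pt^\alpha V_<,\pt_\alpha V),\quad2^{-k}L(\nabla V_<,\pt^\alpha V_<,\pt_\alpha\tilde P_k\psi),\quad2^{-k}L(V_<,\nabla\pt^\alpha V_<,\pt_\alpha\tilde P_k\psi).
\]
Indeed, by \eqref{tri} the first two are bounded by
\[
\eta^2\sum_{k_1\ge k-20>k_2}\sum_{k_3}2^{-\delta|k^*-k|-\delta(k_1-\min(k_2,k_3))}c_{k_1}
\quad\text{and}\quad
\eta^2c_k\sum_{k_1,k_2<k}2^{k_1-k-\delta(k_1-k_2)_+}.
\]
By (iii) and (iv), the third is bounded by $\eta c_k\sum_{k_2<k}2^{k_2-k}$. The commutator formula now gives
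\[
P_k(V\pt^\alpha V^T\pt_\alpha V)\equiv2V_<\pt^\alpha V_<^T\pt_\alpha\psi_k,\qquad0=\pt^\alpha V_<\,P_k(V^T\pt_\alpha V)\equiv\pt^\alpha V_<V_<^T\pt_\alpha\psi_k .
\]
With $A_j^\alpha:=V_{<j}\pt^\alpha V_{<j}^T-\pt^\alpha V_{<j}V_{<j}^T$, Eq.~\eqref{psieq} therefore implies
\begin{equation}\label{para}
\Box\psi_k+2A^\alpha_{k-20}\pt_\alpha\psi_k\equiv P_k\GG .
\end{equation}

\emph{Step 2: the gauge.} Choose $j_0<k-20$ so negative that $A^\alpha_{j_0}\pt_\alpha\psi_k\equiv0$. This is possible because $\nm{A_j}_{L^1L^\infty}\lesssim2^j|I|$. Define
\[
G_{j_0}=\mathrm{Id},\qquad G_{j+1}=G_j(\mathrm{Id}+\Omega_j),\qquad\Omega_j=V_{<j}\psi_j^T-\psi_jV_{<j}^T,\qquad G=G_{k-20}.
\]
In this proof the subscripts of $A$, $G$ and $\Omega$ are labels and do not denote projections. The frequency of $G_j$ is at most $2^{j+2}$. Since $\Omega_j$ is antisymmetric and $|\Omega_j|\lesssim c_j$, the singular values of $G_j$ lie in $[1,1+C\eta^2]$. If $\nm{G_i}_{S^\infty}\le3$ for $i\le j$, then \eqref{mult} gives
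\[
\nm{P_lG_{j+1}}_S\lesssim\sum_{i\ge l-5}2^{-\delta(i-l)_+}c_i\lesssim c_l .
\]
For small $\eta$ this closes the induction. So $G_j\in\A$ uniformly in $j$, and $\nm{G^TG-\mathrm{Id}}_{S^\infty}\lesssim\eta$. By \eqref{para},
\[
\Box(G\psi_k)\equiv GP_k\GG+2(\pt^\alpha G-GA^\alpha_{k-20})\pt_\alpha\psi_k+(\Box G)\psi_k .
\]
It remains to show that the last two terms are negligible.

\emph{Step 3: the connection.} The increment of $\pt^\alpha G_j-G_jA^\alpha_j$ from $j$ to $j+1$ equals
\[
(\pt^\alpha G_j)\Omega_j-G_j\Omega_jA^\alpha_{j+1}-G_j(A^\alpha_{j+1}-A^\alpha_j-\pt^\alpha\Omega_j).
\]
In the last bracket the terms $V_{<j}\pt^\alpha\psi_j^T$ and their transposes cancel. Hence every entry is a sum of terms $h\psi_j\pt^\alpha h'$ with $h,h'\in\A$ of frequency at most $2^{j+3}$. By \eqref{mult} and \eqref{tri},
\[
\nm{h\psi_j\pt^\alpha h'\pt_\alpha\psi_k}_N\lesssim\sum_{l,i\le j+5}2^{-\delta(j-l)_+-\delta(l-i)_+}c_jc_ic_k\lesssim c_j^2c_k .
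\]
The sum over $j$ is $O(\eta^2c_k)$.

\emph{Step 4: the term $\Box G$.} For $F$ of frequency at most $2^{k-10}$ let $\nm F_*=\nm{F\otimes\psi_k}_N$. By (iii), $\nm{hF}_*\lesssim\nm h_{S^\infty}\nm F_*$ for $h$ of frequency at most $2^{k-15}$. Let $j<k-20$ and $\omega_j=2^{-\delta(k-j)/4}\eta c_k$. We claim that
\begin{equation}\label{star}
\nm{\pt^\alpha h\,\pt_\alpha h'}_*+\nm{\Box\psi_j}_*\lesssim\omega_j
\end{equation}
whenever $h,h'\in\A$ have frequency at most $2^{j+3}$. The first bound is \eqref{tri} with $k_1=k$.

For the second we insert Eq.~\eqref{psieq}. Lemma~\ref{force} gives $\nm{P_j\GG}_*\lesssim2^{j-k}\eta c_k$. There remain the terms $P_j(V\pt^\alpha\psi_{k_2}^T\pt_\alpha\psi_{k_3})$, where we may assume $k_2\le k_3$. Those with $k_2>(j+k)/2$ sum to $O(\omega_j)$ by \eqref{hh} and the last estimate in (iii). For the others, write $P_j$ as an average of translations and group $\psi_k$ with the translate of $V$. Then \eqref{mult} and \eqref{tri} give the bound
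\[
\eta^2c_k\sum_l\sum_{k_3\ge k_2}2^{-\delta(k-l)_+-\delta|\max(l,k_3)-k|-\delta(l-k_2)_+}\lesssim\eta^2c_k(k-k_2)^22^{-\delta(k-k_2)} .
\]
Summing over $k_2\le(j+k)/2$ proves \eqref{star}.

By the product rule, \eqref{star} implies $\nm{\Box\Omega_j}_*\lesssim\omega_j$. Since $\nm{\Omega_j}_{S^\infty}\lesssim\eta$, it also implies
\[
\nm{\Box G_{j+1}}_*\le(1+C\eta)\nm{\Box G_j}_*+C\omega_j .
\]
For small $\eta$, iteration from $j_0$ yields $\nm{\Box G}_*\lesssim\eta c_k$.
\end{proof}

\subsection{The estimate at critical regularity}
\begin{theorem}\label{crit}
There are $\eta,\eps_0>0$ such that \eqref{boot} and $\eps\le\eps_0$ imply $c_k\lesssim\eps_k+d_k$ for all $k$, and
\[
\nm c_{\ell^2}+\sup_{t\in I}\nm{\pt\phi(t)}_\HH\lesssim\eps .
\]
\end{theorem}
\begin{proof}
Fix $k$ and let $w=G\psi_k$. Then $\nm w_S\lesssim c_k$ and $\nm{\pt w(1)}_\HH\lesssim\eps_k$. By Lemmas~\ref{force} and~\ref{gauge},
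\[
\nm{\Box w+2G\Pi_{<k-20}\tilde a^\alpha\pt_\alpha\psi_k}_N\lesssim\Delta_k .
\]
Let $\Theta(X)$ be the linear map $M\mapsto G\Pi_{<k-20}MG^{-1}$ on matrices. Insert $\pt\psi_k=G^{-1}(\pt w-\pt G\,\psi_k)$. Using \eqref{int2} and $|\tilde a-\beta(X/R)a|\lesssim2^{-k}(R+|X|)^{-2}$, we find
\[
2^{k(n/2-1)}\nm{G\Pi_{<k-20}\tilde a^\alpha\pt_\alpha\psi_k-\beta(X/R)\Theta[a^\alpha]\pt_\alpha w}_{L^1L^2}\lesssim(\eta+K^{-1})c_k .
\]

The coefficient $\Theta$ is rough, so we freeze it on dyadic shells. It is a bounded Lipschitz function of $G$ and $\Pi_{<k-20}$, both of which lie in $\A$. By \eqref{osc} there are constant linear maps $\theta_m=O(1)$ with
\[
\nm{\Theta-\theta_m}_{L^2L^\infty(\Gamma_m)}\lesssim2^{m/2}c_{-m}\qquad(m\geq-1).
\]
Let $(\chi_m)$ be a dyadic partition of unity on $\R^{1+n}\setminus\{0\}$ with $\chi_m$ supported in $2^{m-1}\le|X|\le2^{m+1}$. Set
\[
B_\alpha=\beta(X/R)\sum_{m\ge-1}\chi_m\,\theta_m[a_\alpha].
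\]
Then $B\in\Sigma_R^{-1}$ with constants that depend only on $n$, and $X^\alpha B_\alpha=0$ by \eqref{radial}. Likewise $X^\alpha(\Theta-\theta_m)[a_\alpha]=0$. By the Cauchy--Schwarz inequality in $t$ and then in $m$,
\begin{align*}
\nm{(\beta(X/R)\Theta[a^\alpha]-B^\alpha)\pt_\alpha w}_{L^1L^2}
&\lesssim\sum_mc_{-m}\nm{\beta(X/R)\chi_m|X|^{-1/2}\pt^\perp w}_{L^2L^2}\\
&\lesssim\eta\,2^{-k(n/2-1)}\nm w_{Y_k}.
\end{align*}
Theorem~\ref{lin} now gives
\[
\nm w_S+\nm w_{Y_k}\lesssim\eps_k+\Delta_k+\eta\nm w_{Y_k},
\]
and the last term is absorbed. Since $\psi_k=G^Tw+(\mathrm{Id}-G^TG)\psi_k$, we obtain
\[
\nm{\psi_k}_S\lesssim\eps_k+C_Kd_k+(K^{-1}+\eta)c_k .
\]
The right-hand side varies slowly in $k$, so it also bounds $c_k$. Choosing $K$ large and $\eta$ small gives $c_k\lesssim\eps_k+d_k$, and \eqref{weak} gives $\nm c_{\ell^2}\lesssim\eps$. Finally, Lemma~\ref{hardy} and Theorem~\ref{rel} yield
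\[
\nm{\pt\phi(t)}_\HH\lesssim\nm{\pt\psi(t)}_\HH+E_{n-2}(t)^{1/2}\lesssim\eps .\qedhere
\]
\end{proof}

\section{Proof of main results}
We first treat compactly supported perturbations and then remove this restriction.

\begin{lemma}\label{compact}
Let the data in Theorem~\ref{main} agree with those of $U^*$ outside a compact set. Then the solution is global and smooth, \textup{(a)} and \textup{(c)} hold, and
\begin{equation}\label{final}
\sup_{t\ge1}E_{n-2}(t)+\int_1^\infty\!\!\int_{\R^n}|X|^{1-n}\ee\,dx\,dt+\int_1^\infty\nm{\phi(t)}^2_{L^\infty(|x|\le t)}\frac{dt}t\lesssim\eps^2 .
\end{equation}
\end{lemma}
\begin{proof}
Eq.~\eqref{wm} is locally well-posed in $H^s\times H^{s-1}$ for $s>n/2$, with persistence of regularity \cite{KSe}. By finite speed of propagation, there is a classical perturbation on a maximal interval $[1,T_+)$. Moreover, $T_+=\infty$ if $\pt\psi$ stays bounded in $H^{s-1}$ on bounded time intervals for some $s>n/2$.

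By Lemma~\ref{cont}, the bound \eqref{boot} holds for $T$ close to $1$. Whenever it holds, Theorem~\ref{crit} improves it to $O(\eps)$. Lemma~\ref{cont} then extends \eqref{boot} by a time step that is uniform on compact subsets of $[1,T_+)$, provided $\eps_0$ is small. So Theorem~\ref{crit} applies for all $T<T_+$.

For $k\ge0$, both $\eps_k$ and $d_k$ are $O(2^{-\sigma k})$, with constants that depend on the data but not on $T$. The same is then true of $c_k$. This gives the required bound with $s=(n+\sigma)/2$, so $T_+=\infty$ and (a) holds. Theorem~\ref{rel} gives (c) and the first two bounds in \eqref{final}.

For the last bound, note that for any constant $z$ the supremum of $|\psi|$ over $|x|\le t$ is at most twice that of $|\psi-z|$ plus the mean of $|\psi|$. On $2^{m-1}\le t\le2^m$ choose $z$ as in \eqref{osc}. Summing over $m$, we bound the last term of \eqref{final} by a multiple of $\nm c_{\ell^2}^2+\iint|X|^{1-n}\ee$.
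\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{rough}}
\begin{proof}
We approximate the data by averaging and projecting back to the sphere, as in \cite{SU}. Let $(\psi_1,\psi_2)$ be the data of $\psi$. By Lemma~\ref{hardy},
\[
\nm{\nabla\psi_1}_\HH+\nm{\psi_2}_\HH+\nm{\langle x\rangle^{-n/2}\psi_1}_{L^2}\lesssim\eps .
\]
For $R\ge1$ let $\zeta(x)=\tau+c_0|x|\beta(x/R)$, where $c_0$ is a small constant. We take $\tau=0$ for smooth data and $\tau=1/R$ otherwise. With a mollifier $\chi$ supported in $\B^n$, put
\[
\bar f(x)=\int f(x+\zeta(x)z)\chi(z)\,dz .
\]
The maps $x\mapsto x+\zeta(x)z$ are uniformly bi-Lipschitz, and their derivatives of order $j\geq1$ are $O(\langle x\rangle^{1-j})$. By Hardy's inequality and interpolation, composition with these maps and multiplication by their Jacobian matrices are bounded on $\HH$. They are also bounded on $L^2$ with any weight $\langle x\rangle^{-s}$. Hence $(\bar\psi_1,\bar\psi_2)$ obeys the same bounds as $(\psi_1,\psi_2)$.

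By Poincar\'e's inequality, $\mathbf e+\bar\psi_1$ lies within $O(\nm{\nabla\psi_1}_{L^n})=O(\eps)$ of the sphere. The weighted $L^2$ bound gives $|\bar\psi_1|\lesssim\eps$ for $|x|\ge2R$. With $\chi_R=1-\beta(\cdot/2R)$ we may therefore define
\[
V_1=\frac{\mathbf e+\chi_R\bar\psi_1}{|\mathbf e+\chi_R\bar\psi_1|},\qquad V_2=\chi_R(\mathrm{Id}-V_1V_1^T)\bar\psi_2 .
\]
The pair $(\RR V_1,\RR V_2+\pt_t\RR\,V_1)$ is smooth, takes values in $T\Sp^n$, and agrees with the data of $U^*$ for large $|x|$. Its distance from the data of $U^*$, measured as in \eqref{small}, is $O(\eps)$. This follows from Lemma~\ref{hardy}(b), Moser's estimate in $\dot H^{n/2}\cap L^\infty$, and the fact that this space acts on $\HH$ by multiplication. Its relative energy is $O(E_p(1))$. So Lemma~\ref{compact} provides global solutions $U_R$ with bounds uniform in $R$.

For smooth data, $U_R$ has the prescribed data on $|x|\le R$. By finite speed of propagation, the $U_R$ eventually agree on every compact set and define the unique global smooth solution $U$.

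For rough data, the approximations converge in $H^1_{\rm loc}\times L^2_{\rm loc}$. A subsequence of $U_R$ converges strongly in $C_tL^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$. This suffices to pass to the limit in the weak form $\pt^\alpha(U\wedge\pt_\alpha U)=0$ of Eq.~\eqref{wm}, including the initial condition.

In both cases (a), (c) and \eqref{final} pass to the limit by lower semicontinuity. It remains to prove the convergence in (b). Let $v(s,y)=\phi(e^s,e^sy)$ and fix a ball $A\subset\R^n$. By \eqref{final}, $s\mapsto v(s)\in L^2(A)$ is Lipschitz and square integrable on $[0,\infty)$. Hence $v(s)\to0$ in $L^2(A)$. By (a), $v(s)$ is bounded in $H^{n/2}(A)$, and interpolation gives convergence in every Sobolev space of lower order.
\end{proof}

\end{document}
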